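\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\esc}{\Omega_{\mathrm{esc}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\title{\Large\textsc{Decay of Velocity Correlations in the Soft Lorentz Gas -- A Non-Perturbative Result}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A classical particle moving among randomly placed scatterers is expected to forget its initial velocity. Existing proofs either pass to a kinetic limit or rely on hyperbolicity. Neither approach applies to smooth scatterers at fixed density, where stable and unstable motion can coexist and recollisions cannot be neglected. We prove that the velocity autocorrelation tends to zero for Poisson distributed, smooth, non-negative radial scatterers whose radii have a dilation analytic law, such as a Gamma or log-normal law. This holds in every dimension $d\geq2$, at every density and at every positive energy. It can fail when all radii are equal. Moreover, the resolvent of the Liouville operator continues analytically across all non-zero real frequencies. Hence there is no singular spectrum away from zero, and the Kubo conductivity exists and is analytic there. Finally, the orbits that escape to infinity are either negligible or form a single ergodic component, on which the dynamics is a Kolmogorov flow.
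\end{abstract}

\section{Introduction}

The subject of this work is Newton's equation in a smooth Poisson potential, known as the soft Lorentz gas. Transport in this model is described by the velocity autocorrelation and its Fourier transform; see \cite{spohn}. The first questions are whether the autocorrelation decays at all, and whether the limit in the Kubo formula exists. To our knowledge, both have been open for smooth random scatterers at fixed density in dimension $d\geq 2$. For scatterers of random size we answer the first question, and we answer the second at all non-zero frequencies. No parameter is assumed to be small.

Earlier results fall mainly into two groups. The first concerns kinetic limits, in which recollisions become negligible. Low density is treated in \cite{gallavotti,spohn78,bbs} and weak coupling in \cite{kp}. The works \cite{kr,lt} reach longer times, which are still tied to the small parameter. The second group concerns hard dispersing scatterers and uses hyperbolicity. We mention \cite{bs} for periodic arrays, \cite{lenci,cl} for ergodicity and K-mixing of aperiodic ones, and the recent survey \cite{dl}. Some special smooth potentials on the torus are hyperbolic as well \cite{donnay}, but in general smoothing a billiard creates elliptic islands \cite{trk}. Closest to our setting is the paper of Knauf and Schumacher \cite{ks}. They construct the asymptotic velocity in a random potential, study its distribution, and discuss obstructions to ergodicity.

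Our proof makes no estimate on the stability of orbits. Its first part carries the complex dilations of \cite{ac,bc} over to classical mechanics. We dilate the law of the scatterers inside the expansion of Gallavotti \cite{gallavotti}. The cost is controlled by the volume that a single orbit sweeps out, which grows at most linearly in time in every dimension. Dilations were applied to the expansion coefficients of Poisson Schr\"odinger operators in \cite{hk}, and small real rescalings of a random environment are used for fluctuation bounds in \cite{chatterjee}. The second part treats zero frequency. It combines Hopf's comparison of past and future, in the form of Rokhlin and Sinai \cite{rs}, with local changes of the environment, in the spirit of the indistinguishability theorem of Lyons and Schramm \cite{ls}.

\subsection{The soft Lorentz gas}

Fix $d\geq2$, an energy $E>0$, and a non-zero radial function $\phi\in C_c^\infty(\R^d)$ with $\phi\geq0$. We normalize it so that the closed unit ball is the smallest centered ball containing its support. We do not assume that $\phi$ is monotone.

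A \emph{scatterer} is a point $a=(y,r)$ of $\Gamma:=\R^d\times(0,\infty)$. It occupies the closed ball $B_a$ with center $y$ and radius $r$. We say that $a$ meets, or lies in, a set if $B_a$ does. An \emph{environment} is a set $\eta\subset\Gamma$ such that each compact subset of $\R^d$ is met by finitely many $a\in\eta$. The particle moves according to
\begin{equation}
\ddot q=-\nabla U_\eta(q),\qquad U_\eta(x):=\sum_{(y,r)\in\eta}\phi\Big(\frac{x-y}{r}\Big).
\end{equation}
Under $\PP$, the environment is a Poisson process with intensity $\lambda(\dd a):=\dd y\,p(r)\,\dd r$.

\begin{assumption}\label{ass}
The function $p\geq0$ is not identically zero. For some $\theta_0\in(0,1)$ it extends holomorphically to the sector $|\arg r|<2\theta_0$, and
\begin{equation}
\int_0^\infty(1+r)^d\sup_{\theta\in\C,\,|\theta|\leq\theta_0}|p(e^\theta r)|\,\dd r<\infty .
\end{equation}
\end{assumption}

This assumption is in force throughout. Every positive multiple of a Gamma or log-normal density satisfies it. In particular, the density of scatterers is arbitrary, and they may overlap.

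The energy shell without its equilibrium points,
\[
\Sigma_\eta:=\big\{(x,v):\tfrac12|v|^2+U_\eta(x)=E,\ (v,\nabla U_\eta(x))\neq0\big\},
\]
is a manifold of dimension $2d-1$. Since $|v|\leq\sqrt{2E}$, the flow $\varphi^\eta_t$ on it exists for all times. It preserves the Liouville measure, which in the coordinates $x$ and $e=v/|v|$ is, up to a constant factor,
\[
\dd\ell_\eta:=w_\eta(x)\,\dd x\,\dd e,\qquad w_\eta:=(E-U_\eta)^{(d-2)/2}\,\mathbf 1_{\{U_\eta<E\}}.
\]
Here $\dd e$ is the uniform probability measure on $S^{d-1}$.

We observe the environment from the particle. Let $\Omega$ be the set of states $\omega=(\eta,v)$ with $(0,v)\in\Sigma_\eta$, and let $q_\omega$ be the solution starting at $(0,v)$. Writing $\eta-x$ for the translated environment, we set
\begin{equation}
T_t\omega:=\big(\eta-q_\omega(t),\dot q_\omega(t)\big),\qquad
\dd\mu:=Z^{-1}w_\eta(0)\,\PP(\dd\eta)\,\dd e,\qquad Z:=\EE\,w_\eta(0)>0 .
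\end{equation}
The flow $T_t$ preserves $\mu$; see Lemma \ref{lem:inv}. The \emph{Liouville operator} is the self-adjoint operator $L$ on $L^2(\mu)$ defined by $e^{-itL}g=g\circ T_t$. We denote by $\Pi$ the orthogonal projection onto $\ker L$, the space of invariant functions. The correlation functions are
\begin{equation}
C_{f,g}(t):=\langle f,g\circ T_t\rangle,\qquad
C_v(t):=\int\dot q_\omega(0)\cdot\dot q_\omega(t)\,\dd\mu(\omega).
\end{equation}

\subsection{Complex dilation}

For real $\theta$, multiply the centers and radii of all scatterers by $e^\theta$. The new orbits are dilated copies of the old ones, traversed with the same velocities:
\begin{equation}\label{eq:scal}
q_{(e^\theta\eta,v)}(e^\theta t)=e^\theta q_{(\eta,v)}(t).
\end{equation}
The intensity transforms as $\lambda(e^\theta A)=\lambda_\theta(A)$, where
\begin{equation}
\lambda_\theta(\dd a):=\dd y\,p_\theta(r)\,\dd r,\qquad p_\theta(r):=e^{(d+1)\theta}p(e^\theta r).
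\end{equation}
The last formula makes sense for complex $|\theta|\leq\theta_0$. By Assumption \ref{ass},
\begin{equation}\label{eq:m}
m(r):=\sup_{|\theta|\leq\theta_0}|p_\theta(r)|\qquad\text{satisfies}\qquad\int_0^\infty(1+r)^dm(r)\,\dd r<\infty.
\end{equation}

\begin{definition}[Analytic observables]
Let $|a|$ be the Euclidean norm of $a\in\Gamma\subset\R^{d+1}$. Let $\mathcal U$ be the set of finite sums
\[
u(a)=\sum_jc_j(a/|a|)\,(s_j+|a|)^{-d-1},
\]
where $s_j>0$ and $c_j\geq0$ is continuous on $S^d$. Put $\eta(u):=\sum_{a\in\eta}u(a)$. We denote by $\mathcal D$ the complex linear span of the functions $\psi(v)e^{-\eta(u)}$ with $u\in\mathcal U$ and $\psi$ real, bounded and Borel.
\end{definition}

The components of $v$ belong to $\mathcal D$. Set $\theta_1:=\min\{\theta_0/2,\pi/(2d+2)\}$. For $|\theta|<\theta_1$, define $u_\theta$ by replacing $s_j+|a|$ with $s_j+e^\theta|a|$. Then $u_\theta(a)$ is holomorphic in $\theta$, equals $u(e^\theta a)$ for real $\theta$, and satisfies
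\begin{equation}\label{eq:u}
\Re u_\theta\geq0,\qquad|u_\theta(y,r)|\leq K_u(1+|y|)^{-d-1}.
\end{equation}

\subsection{Escaping orbits}

\begin{definition}\label{def:esc}
\begin{enumerate}[(i)]
\item An orbit \emph{escapes} if $|q(t)|\to\infty$ as $t\to+\infty$ and as $t\to-\infty$. The corresponding states form the invariant set $\esc$.
\item A function or partition on $\Omega$ is \emph{local} if it depends only on $v$ and on the scatterers that meet some fixed ball.
\item Two states $\omega,\omega'$ are \emph{forward asymptotic} if, for every local $f$, we have $f(T_t\omega)=f(T_t\omega')$ for all sufficiently large $t$. \emph{Backward asymptotic} states are defined with $t\to-\infty$.
\end{enumerate}
\end{definition}

A measure preserving flow is a \emph{Kolmogorov flow} if there is a $\sigma$-algebra whose images under the flow increase with $t$, generate the full $\sigma$-algebra, and have trivial intersection. Such a flow is ergodic, is mixing of all orders, and has countable Lebesgue spectrum \cite{cfs}.

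\section{Main results}

\begin{theorem}[Decay of velocity correlations]\label{thm:v}
For $\mu$-almost every $\omega$ we have $q_\omega(t)/t\to0$, and
\[
\lim_{t\to\infty}C_v(t)=0 .
\]
More precisely, $C_v(t)=\int e^{-i\nu t}\sigma(\nu)\,\dd\nu$ with an integrable function $\sigma\geq0$ that is real analytic on $\R\setminus\{0\}$ and has only isolated zeros there. The Kubo limit
\[
\lim_{\epsilon\downarrow0}\int_0^\infty e^{(i\nu-\epsilon)t}C_v(t)\,\dd t
\]
exists for every real $\nu\neq0$ and is analytic in $\nu$.
\end{theorem}

This follows from the next two theorems. The first controls all non-zero frequencies, and the second excludes an atom at zero.

\begin{theorem}[Analytic continuation]\label{thm:an}
The space $\mathcal D$ is dense in $L^2(\mu)$. There are $\kappa,c>0$ such that the following holds for all $f,g\in\mathcal D$.
\begin{enumerate}[(i)]
\item $C_{f,g}$ extends holomorphically from $(0,\infty)$ to the sector $|\arg t|<\theta_1$, and
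\begin{equation}\label{eq:sector}
|C_{f,g}(e^{i\alpha}t)|\leq K_{f,g}\,e^{\kappa\alpha^2t},\qquad t>0,\quad|\alpha|<\theta_1 .
\end{equation}
In particular, $C_{f,g}^{(n)}(t)=O(t^{-n/2})$ as $t\to\infty$, for every $n$.
\item $\langle f,(L-z)^{-1}g\rangle$ extends holomorphically from the upper half-plane to
\begin{equation}\label{eq:region}
\big\{z\in\C:\ \Im z>-c\min\{|\Re z|,|\Re z|^2\}\big\}.
\end{equation}
\end{enumerate}
Consequently, $L$ is purely absolutely continuous on $(\ker L)^\perp$, and
\begin{equation}\label{eq:relmix}
\lim_{t\to\infty}C_{f,g}(t)=\langle f,\Pi g\rangle\qquad\text{for all }f,g\in L^2(\mu).
\end{equation}
\end{theorem}

\begin{theorem}[Escaping orbits]\label{thm:K}
If $\mu(\esc)>0$, then $T_t$ is a Kolmogorov flow on $\esc$ with respect to $\mu(\,\cdot\,|\esc)$.
\end{theorem}

\begin{remark}
Theorems \ref{thm:v} and \ref{thm:an} can fail if all radii equal one. Take $\phi(x)=A|x|^2$ for $|x|\leq1/2$, with $A>4E$. With positive probability the particle sits in the well of an isolated scatterer and oscillates with frequency $\sqrt{2A}$ forever. The spectral measure of the velocity then has atoms at $\pm\sqrt{2A}$, so $C_v$ does not tend to zero. The same wells show that the flow need not be ergodic for random radii, so $\Pi$ is needed in \eqref{eq:relmix}. By \eqref{eq:relmix}, every ergodic component of positive measure is mixing.
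\end{remark}

\begin{remark}
We obtain no rate for the convergence $C_v(t)\to0$, and we do not prove diffusion. We also do not decide whether $\mu(\esc)>0$, which is expected for $d\geq3$ at high energy. Theorems \ref{thm:v} and \ref{thm:an} hold in either case.
\end{remark}

Below, $K$ denotes constants that do not depend on $t$, $\theta$ or $\alpha$, and $B(x,\rho)$ denotes an open ball.

\section{Proof of the main results}

Section \ref{sec:formula} expresses a correlation function through the scatterers that the orbit meets. Sections \ref{sec:gen} and \ref{sec:key} provide the lemmas, and the three theorems are proved in Sections \ref{sec:pan}--\ref{sec:pv}. The results quoted from the literature are stated in Appendix \ref{app:known}.

\subsection{Preliminary correlation formula}\label{sec:formula}

Let $\xi$ be a finite family of scatterers with $U_\xi(0)<E$, and let $e\in S^{d-1}$. Write $q_\xi$ for the orbit of energy $E$ in the potential $U_\xi$ that leaves the origin in the direction $e$. For $t>0$, put
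\[
S=S_t(\xi,e):=\{a\in\Gamma:\ B_a\cap q_\xi([0,t])\neq\emptyset\}.
\]
Let $\mathcal A^n_t(e)$ be the set of $\xi\in\Gamma^n$ with $U_\xi(0)<E$ whose entries all lie in $S_t(\xi,e)$.

\begin{lemma}\label{lem:formula}
Let $f=\psi(v)e^{-\eta(u)}$ and $g=\psi'(v)e^{-\eta(u')}$. For $t>0$ and real $\theta$ with $|\theta|<\theta_1$,
\begin{align}\label{eq:formula}
C_{f,g}(e^\theta t)=\frac1Z\sum_{n\geq0}\frac1{n!}\int\dd e\int_{\mathcal A_t^n(e)}&\lambda_\theta^{\otimes n}(\dd\xi)\;e^{-\lambda_\theta(S)}\,
w_\xi(0)\,\psi(\dot q_\xi(0))\,\psi'(\dot q_\xi(t))\notag\\
&\times\exp\Big(-\xi(h_\theta)-\int_{\Gamma\setminus S}(1-e^{-h_\theta})\,\dd\lambda_\theta\Big),
\end{align}
where $h_\theta(y,r):=u_\theta(y,r)+u'_\theta(y-q_\xi(t),r)$. Furthermore, every positive measure $\Lambda\leq\dd y\,m(r)\,\dd r$ satisfies
\begin{equation}\label{eq:norm}
\sum_{n\geq0}\frac1{n!}\int_{\mathcal A_t^n(e)}\Lambda^{\otimes n}(\dd\xi)\,e^{-\Lambda(S)}\leq1 .
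\end{equation}
\end{lemma}

\begin{proof}
Fix $e$ and an environment with $U_\eta(0)<E$. There is exactly one finite set $\xi\subset\eta$ such that
\[
\xi\subset S_t(\xi,e)\qquad\text{and}\qquad(\eta\setminus\xi)\cap S_t(\xi,e)=\emptyset .
\]
Indeed, the second condition implies that $q_\xi$ solves the equation of motion in $U_\eta$ on $[0,t]$. Hence $\xi$ must be the set of scatterers met by the true orbit, and this set satisfies both conditions. For it we also have $w_\xi(0)=w_\eta(0)$.

Sum over all finite $\xi\subset\eta$ subject to these conditions and apply \eqref{eq:mecke}. Then integrate out the remaining scatterers with \eqref{eq:laplace}. This gives \eqref{eq:formula} for $\theta=0$. The same computation for a Poisson process of intensity $\Lambda$ shows that the left side of \eqref{eq:norm} is the probability of $\{U_\eta(0)<E\}$.

For real $\theta$, use the case $\theta=0$ at time $e^\theta t$, and substitute $a\mapsto e^\theta a$ in every integral over $\Gamma$. By \eqref{eq:scal} we have $S_{e^\theta t}(e^\theta\xi,e)=e^\theta S_t(\xi,e)$, while $w_\xi(0)$ and the two velocities are unchanged. This gives \eqref{eq:formula}.
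\end{proof}

\subsection{General ingredients}\label{sec:gen}

For a function $F$ on $\Omega$ and $z=(x,v)\in\Sigma_\eta$, we write $F(\eta;z):=F(\eta-x,v)$. The following standard fact is proved in Appendix \ref{app:inv}.

\begin{lemma}\label{lem:inv}
The flow $T_t$ preserves $\mu$. A Borel function $F$ vanishes $\mu$-a.e.\ if and only if, for $\PP$-a.e.\ $\eta$, the function $F(\eta;\cdot)$ vanishes $\ell_\eta$-a.e.
\end{lemma}

\begin{lemma}\label{lem:dense}
$\mathcal D$ is dense in $L^2(\mu)$.
\end{lemma}

\begin{proof}
Almost surely $\sum_{a\in\eta}(1+|a|)^{-d-1}<\infty$. For such $\eta$ and continuous $c\geq0$, the function
\[
s\mapsto\sum_{a\in\eta}c(a/|a|)(s+|a|)^{-d-1}
\]
is meromorphic on $\C$. It is determined by its values at positive rational $s$, and its principal parts determine $\sum_{a\in\eta,\,|a|=\rho}c(a/|a|)$ for every $\rho$. As $c$ runs through a countable dense set, these numbers determine $\eta$.

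Thus countably many elements of $\mathcal D$ separate the points of a standard Borel space of full measure, and therefore generate its $\sigma$-algebra. Since $\mathcal D$ is an algebra of bounded functions, contains the constants and is closed under conjugation, the monotone class theorem gives the claim.
\end{proof}

\begin{lemma}\label{lem:sard}
Let $\Phi:X\to Y$ be a smooth map between manifolds, and let $G\subset X$ have full measure. Then $\Phi(X)\setminus\Phi(G)$ is a null set.
\end{lemma}

\begin{proof}
The critical values form a null set by Sard's theorem. The regular points are covered by countably many coordinate boxes on which $\Phi$ is a projection. By Fubini's theorem, almost every fiber of such a box meets $G$.
\end{proof}

The next lemma concerns a single scatterer. Its proof is the classical Abel inversion of the deflection function; compare \cite[\S18]{ll}.

\begin{lemma}\label{lem:defl}
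Let $E'>0$, and let $\chi(b)$ be the signed deflection angle in the potential $\phi$ at energy $E'$ and impact parameter $b$. Then $\chi$ is smooth near $b=1$ and $\chi(1)=0$. There are $b<1$ arbitrarily close to $1$ with $\chi(b)\chi'(b)\neq0$.
\end{lemma}

\begin{proof}
For $b=1$ the orbit is a straight line. Smooth dependence on the initial data gives the first two claims.

Regard $\phi$ as a function of the radius $\rho$, and put $W(\rho):=\rho\sqrt{1-\phi(\rho)/E'}$. This function has positive derivative on a neighborhood of $[1,\infty)$. Let $\rho(W)$ be its inverse, and let $\gamma(W):=\log(\rho(W)/W)$, which vanishes for $W\geq1$. For $b<1$ close to $1$, conservation of energy and angular momentum gives
\[
\chi(b)=\pi-2b\int_b^\infty\frac{\dd\log\rho(W)}{\sqrt{W^2-b^2}}=-2b\int_b^1\frac{\gamma'(W)\,\dd W}{\sqrt{W^2-b^2}} .
\]
Exchanging the order of integration, we obtain $\int_s^1\chi(b)(b^2-s^2)^{-1/2}\,\dd b=\pi\gamma(s)$. If $\chi$ vanished on an interval $(1-\delta,1)$, then $\gamma$ and $\phi$ would vanish near $1$, contrary to our normalization. So $\chi^2$ is non-constant on each such interval, which proves the last claim.
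\end{proof}

\subsection{Key lemmas}\label{sec:key}

The first lemma says that $\lambda_{i\alpha}$ fails to be positive only at second order in $\alpha$. It rests on Glaeser's inequality for non-negative functions \cite{glaeser}, whose short proof we include.

\begin{lemma}\label{lem:quad}
There is $\kappa>0$ such that, for $|\alpha|<\theta_1$ and all $t,\xi,e$,
\[
\big(|\lambda_{i\alpha}|-\Re\lambda_{i\alpha}\big)\big(S_t(\xi,e)\big)\leq\kappa\alpha^2(1+t).
\]
\end{lemma}

\begin{proof}
Fix $r$, and write $P(\theta):=p_\theta(r)$ and $A:=2m(r)/\theta_0^2>0$. Cauchy's estimates give $|P'(0)|\leq m(r)/\theta_0$ and
\begin{equation}\label{eq:taylor}
|P(\theta)-P(0)-\theta P'(0)|\leq A|\theta|^2,\qquad|\theta|\leq\theta_0/2 .
\end{equation}
Insert the real number $\theta=-P'(0)/(2A)$, whose modulus is at most $\theta_0/4$. Since $P(\theta)\geq0$, we get $P'(0)^2\leq4AP(0)$. Therefore $|P(0)+i\alpha P'(0)|\leq P(0)+2A\alpha^2$. Using \eqref{eq:taylor} again, we find
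\[
|p_{i\alpha}(r)|-\Re p_{i\alpha}(r)\leq4A\alpha^2=8\theta_0^{-2}m(r)\,\alpha^2 .
\]
The curve $q_\xi([0,t])$ has length at most $\sqrt{2E}\,t$, so it is covered by $K(1+t)$ unit balls. Hence $\{y:(y,r)\in S\}$ has volume at most $K(1+t)(1+r)^d$. Integrate over $r$ and use \eqref{eq:m}.
\end{proof}

The other two lemmas are deterministic. They show that finitely many small scatterers can lead the particle exactly from one prescribed orbit onto another, with an adjustable delay. All solutions in them have energy $E$.

\begin{lemma}[Turning a corner]\label{lem:corner}
Let $U$ be smooth and $U(x)<E$. Let $q_-$ and $q_+$ be solutions in the potential $U$ with $q_\pm(0)=x$, whose directions at time $0$ are $e$ and $e'\neq\pm e$, respectively. Then there is $n$ such that, for every small $\epsilon>0$, one can place a family $\xi$ of $n$ scatterers in $B(x,\epsilon)$ with the following property. The solution in $U+U_\xi$ that enters $B(x,\epsilon)$ as $q_-(t)$ just before time $0$ stays in this ball until it leaves as $q_+(t-\tau(\epsilon))$. The delay $\tau(\epsilon)$ is continuous, and $\tau(\epsilon)/\epsilon$ has a negative limit as $\epsilon\downarrow0$.
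\end{lemma}

\begin{proof}
In the variables $y=(q-x)/\epsilon$ and $t/\epsilon$, the background potential becomes $U(x+\epsilon y)$. It is smooth in $\epsilon$ up to and including $\epsilon=0$. At $\epsilon=0$ the particle moves freely between the added scatterers, with kinetic energy $E':=E-U(x)$. We solve this problem first.

\emph{Step 1: A polygon.} Let $\beta\in(0,\pi)$ be the angle between $e$ and $e'$. By Lemma \ref{lem:defl}, choose $b_*<1$ near $1$ with $\chi'(b_*)\neq0$ and $0<\chi_*:=|\chi(b_*)|<\beta/3$. Write $\beta$ as a sum of $n\geq3$ angles in $(0,\chi_*]$, the last two of which equal $\chi_*$. Turning from $e$ to $e'$ by these angles gives $n-1$ intermediate directions. Each is a combination of $e$ and $e'$ with positive coefficients.

Take a short edge in each intermediate direction. The sum of these edges is $se+s'e'$ with small $s,s'>0$, and their total length is less than $s+s'$. We obtain a polygonal line that runs from $-e$ to $-se$, then along these edges to $s'e'$, and then to $e'$. It is simple, because it is strictly monotone in the direction $e+e'$. Its $n$ corners lie in $B(0,1/2)$, and its length is less than $2$.

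For $\zeta=(y,f)\in S^{d-1}\times S^{d-1}$ near $\zeta_0:=(e',e')$, move the last corner to $y-(1-s')f$ and the endpoint to $y$. The polygon then leaves the unit ball at $y$ in the direction $f$. Only its last two angles change, and they remain close to $\chi_*$.

\emph{Step 2: The scatterers.} Consider a corner at $y_*$ with incoming direction $f_1$ and outgoing direction $f_2$. Its angle equals $|\chi(b)|$ for some $b$, by the intermediate value theorem. At the last two corners we choose $b$ near $b_*$ as a smooth function of $\zeta$, which is possible because $\chi'(b_*)\neq0$. Place a scatterer of radius $r$ with center
\[
y_*+\operatorname{sgn}\chi(b)\,\frac{rb}{\cos(\chi(b)/2)}\,\frac{f_1-f_2}{|f_1-f_2|}.
\]
The two sides of the corner then lie on the incoming and outgoing lines of a scattering orbit with impact parameter $rb$.

Fix $r$ so small that the scatterers are disjoint and each meets only the two sides of its own corner. This defines a family $\xi(\zeta)$ that is smooth in $\zeta$. The orbit entering at $(-e,e)$ follows the polygon except within distance $O(r)$ of the corners, and it leaves the unit ball transversally at $\zeta$. It spends time $O(r)$ near the corners. For small $r$, its crossing time at $\zeta=\zeta_0$ is therefore less than $2/\sqrt{2E'}$.

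\emph{Step 3: Positive $\epsilon$.} The rescaled $q_-$ enters the unit ball with position and direction $\zeta_-(\epsilon)$, and the rescaled $q_+$ leaves it with $\zeta_+(\epsilon)$. By transversality both are smooth in $\epsilon$, with $\zeta_-(0)=(-e,e)$ and $\zeta_+(0)=\zeta_0$.

Let $\Psi(\epsilon,\zeta)$ be the position and direction at the first exit of the orbit that starts at $\zeta_-(\epsilon)$ in the potential $U(x+\epsilon\,\cdot)+U_{\xi(\zeta)}$. This map is smooth near $(0,\zeta_0)$, and $\Psi(0,\zeta)=\zeta$. The implicit function theorem gives a smooth solution $\zeta(\epsilon)$ of $\Psi(\epsilon,\zeta)=\zeta_+(\epsilon)$. At the exit the speeds agree as well, by conservation of energy. Scaling $\xi(\zeta(\epsilon))$ back gives the required scatterers.

Finally, $\tau(\epsilon)/\epsilon$ is the rescaled crossing time of the new orbit minus that of the curve formed by $q_-$ and $q_+$. The latter tends to $2/\sqrt{2E'}$, so Step 2 gives the last claim.
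\end{proof}

\begin{lemma}[Joining two rays]\label{lem:join}
Let $U\geq0$ be smooth. Let $q_-$ be a solution on $(-\infty,0]$ and $q_+$ a solution on $[0,\infty)$, both tending to infinity. Assume that $q_-(0)$ and $q_+(0)$ lie in the same component of $\{U<E\}$, and that $q_+$ is not part of the complete orbit of $q_-$, traversed in either direction.

Then there are $n\in\N$, a ball $B$ and a bounded open interval $J\neq\emptyset$ with the following property. For each $\tau\in J$ there is a family $\xi$ of $n$ scatterers in $B$ such that some solution in $U+U_\xi$ equals $q_-(t)$ near $t=-\infty$ and $q_+(t-\tau)$ near $t=+\infty$.
\end{lemma}

\begin{proof}
By a \emph{broken orbit} we mean a continuous curve $c:\R\to\R^d$ with three properties. It is a solution except at finitely many break times. At these times $U(c)<E$. Near $\pm\infty$ it agrees with a time shift of $q_\pm$.

Broken orbits exist. Indeed, solutions in $\{U<E\}$ are reparametrized geodesics of the metric $(E-U)\,\dd x^2$, and any two points of a connected Riemannian manifold are joined by a piecewise geodesic. Choose a broken orbit with the least number $N$ of breaks. By assumption $N\geq1$.

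We may suppose that each break point is visited exactly once. Since $c$ tends to infinity, a break point has a first and a last visit, and we delete the part of the curve between them. This creates no new break point, does not increase the number of breaks, and adds no visit to any other point. We do this for each break point in turn.

By minimality the direction changes at each break. It is also not reversed there. Suppose that it is reversed at a break time $t_0$. Then $c(t_0+s)=c(t_0-s)$ for $0\leq s\leq s_0$, where $s_0$ is the distance to the nearest other break time. If $N=1$, this contradicts the assumption on $q_+$. If $N\geq2$, deleting $(t_0-s_0,t_0+s_0]$ lowers the number of breaks.

Now take small disjoint balls around the break points. Each break point is visited once and $c$ tends to infinity, so each ball meets $c$ only in one short arc through its center. Apply Lemma \ref{lem:corner} in each ball. The resulting solution follows $c$ outside the balls, up to delays. Keep all radii but one fixed. The total delay is a continuous non-constant function of the remaining radius, so its values contain an interval.
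\end{proof}

\subsection{Proof of Theorem \ref{thm:an}}\label{sec:pan}

Density is Lemma \ref{lem:dense}. By linearity we may take $f$ and $g$ as in Lemma \ref{lem:formula}.

\paragraph{Continuation in time.}
Fix $t>0$ and let $\theta$ be complex with $|\theta|<\theta_1$. On the right side of \eqref{eq:formula}, the orbits and the sets $S$ and $\mathcal A_t^n(e)$ do not depend on $\theta$. By \eqref{eq:u} we have $\Re h_\theta\geq0$, and hence $|1-e^{-h_\theta}|\leq|h_\theta|$. The second line of \eqref{eq:formula} is therefore holomorphic in $\theta$ and bounded by a constant independent of $t$, $\xi$ and $e$.

All the sets $S$ are contained in the set of scatterers that meet the closed ball of radius $\sqrt{2E}\,t$ around the origin. That set has finite measure $M_t$ with respect to $\dd y\,m(r)\,\dd r$. So the $n$-th term of the series is holomorphic and bounded by $Ke^{M_t}M_t^n/n!$. Thus $\theta\mapsto C_{f,g}(e^\theta t)$ extends to the disc $|\theta|<\theta_1$. By the identity theorem, the extensions for different $t$ fit together to a holomorphic extension of $C_{f,g}$ to the sector.

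For $\theta=i\alpha$, take absolute values in \eqref{eq:formula} and write
\[
|e^{-\lambda_{i\alpha}(S)}|=e^{-|\lambda_{i\alpha}|(S)}\,e^{(|\lambda_{i\alpha}|-\Re\lambda_{i\alpha})(S)} .
\]
Lemma \ref{lem:quad} bounds the last factor by $e^{\kappa\alpha^2(1+t)}$. What remains is bounded by a constant, by \eqref{eq:norm} with $\Lambda=|\lambda_{i\alpha}|$. This proves \eqref{eq:sector}.

For large $t$, the points of the disc with center $t$ and radius $\sqrt t$ have argument $O(t^{-1/2})$. Hence $C_{f,g}$ is bounded on this disc, uniformly in $t$, and Cauchy's estimates give the bound on the derivatives.

\paragraph{Continuation in frequency.}
For $\Im z>0$ we have $\langle f,(L-z)^{-1}g\rangle=i\int_0^\infty e^{izt}C_{f,g}(t)\,\dd t$. If $z$ is far up the imaginary axis, \eqref{eq:sector} allows us to rotate the path of integration:
\[
\langle f,(L-z)^{-1}g\rangle=ie^{i\alpha}\int_0^\infty\exp(ize^{i\alpha}t)\,C_{f,g}(e^{i\alpha}t)\,\dd t,\qquad|\alpha|<\theta_1 .
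\]
The right side is holomorphic in the half-plane $H_\alpha:=\{\Im(e^{i\alpha}z)>\kappa\alpha^2\}$. Any two of these half-planes intersect in a convex set that contains the far part of the positive imaginary axis. The formulas therefore define one holomorphic function on $\bigcup_\alpha H_\alpha$.

Given a real $\nu\neq0$, choose $\alpha$ with the sign of $\nu$ and $|\alpha|=\min\{|\nu|/(4\kappa),\theta_1/2\}$. Then $\nu\sin\alpha-\kappa\alpha^2\geq|\nu\alpha|/4$. Hence $H_\alpha$ contains $\nu-i\delta$ for $0\leq\delta<|\nu\alpha|/4$. So the union contains a region of the form \eqref{eq:region}.

\paragraph{Spectral consequences.}
By (ii) and Stone's formula, the spectral measure of each $f\in\mathcal D$ has a real analytic density on $\R\setminus\{0\}$. Thus $(1-\Pi)\mathcal D$ lies in the absolutely continuous subspace of $L$. This subspace is closed and $\mathcal D$ is dense, so it equals $(\ker L)^\perp$. The Riemann--Lebesgue lemma gives \eqref{eq:relmix}. \qed

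\subsection{Proof of Theorem \ref{thm:K}}

The Borel $\sigma$-algebra of $\Omega$ is generated by an increasing sequence of finite local partitions. By Appendix \ref{app:erg}, it suffices to show that each such partition has trivial tail under $T_1$ on $\esc$.

Consider a set in this tail. Since the forward and backward tails agree, its indicator has two Borel versions $F^\pm:\Omega\to\{0,1\}$ such that
\begin{itemize}
\item $F^+$ takes equal values on forward asymptotic states;
\item $F^-$ takes equal values on backward asymptotic states;
\item $F^+=F^-$ almost everywhere on $\esc$.
\end{itemize}
To get $F^+$, choose for each $n$ a version that depends only on the cells visited at integer times $\geq n$, and take the upper limit as $n\to\infty$. We get $F^-$ in the same way. For $s\in\Q$, the functions $F_s^\pm:=F^\pm\circ T_s$ have the same three properties. We must show that $F^-$ is almost everywhere constant on $\esc$.

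\paragraph{Step 1: Modified environments.}
Call an environment $\eta$ \emph{good} if $F_s^+(\eta;z)=F_s^-(\eta;z)$ for all $s\in\Q$ and $\ell_\eta$-a.e.\ escaping $z$. By Lemma \ref{lem:inv}, almost every environment is good.

For $k\in\N$, let $\eta^k$ be obtained from $\eta$ by deleting the finitely many scatterers that meet $B(0,k)$. Its law is $\PP$ conditioned on an event of positive probability. Since $p$ is analytic and non-zero, $\lambda$ is equivalent to Lebesgue measure. It follows from \eqref{eq:mecke} that, for almost every $\eta$,
\begin{equation}\label{eq:good}
\eta^k\cup\xi\quad\text{is good for all $k,n\in\N$ and Lebesgue-a.e.\ }\xi\in\Gamma^n .
\end{equation}
We fix such an $\eta$ until the end of Step 3. We abbreviate $\varphi_t:=\varphi_t^\eta$ and $F^\pm_s(z):=F^\pm_s(\eta;z)$.

\paragraph{Step 2: Linked points.}
Fix $k,n$, and let $l\in\N$ be so large that the deleted scatterers lie in $B(0,l)$. Let $\Gamma_l$ be the open set of scatterers that lie in $B(0,l)$, and put
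\[
\Sigma^l:=\{(x,v)\in\Sigma_\eta:|x|>l\}.
\]
For every $\xi\in\Gamma_l^n$, this is also an open part of the energy shell of $\eta^k\cup\xi$, with the same vector field and measure. Let $\Sigma^l_-$ be the set of points whose backward orbit stays in $\Sigma^l$ and tends to infinity. Define $\Sigma^l_+$ with the forward orbit.

Call $(z,z',t)\in\Sigma^l_-\times\Sigma^l_+\times(0,\infty)$ \emph{linked} if $\varphi_t^{\eta^k\cup\xi}(z)=z'$ for some $\xi\in\Gamma_l^n$. The last condition defines a $\sigma$-compact subset of $\Sigma^l\times\Sigma^l\times(0,\infty)$, so the linked triples form a Borel set. We claim that all linked triples outside a null set satisfy
\begin{equation}\label{eq:link}
F_s^-(z)=F_s^+(\varphi_{-t}z')\qquad\text{for all }s\in\Q .
\end{equation}

For $z\in\Sigma^l_-$, let $G_z$ be the set of $\xi\in\Gamma_l^n$ such that, in the environment $\eta^k\cup\xi$, either $z$ does not escape or $F_s^+=F_s^-$ at $z$ for all $s\in\Q$. By \eqref{eq:good} and Fubini's theorem, $G_z$ has full measure for almost every $z$. Fix such a $z$. The map
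\[
(\xi,t)\mapsto\big(\varphi_t^{\eta^k\cup\xi}(z),t\big)
\]
is smooth on the open set where its first component lies in $\Sigma^l$. By Lemma \ref{lem:sard}, almost every $(z',t)$ in its range has a preimage with $\xi\in G_z$.

Suppose in addition that $z'\in\Sigma^l_+$. At negative times, the modified orbit of $z$ equals its original orbit. From time $t$ on, it equals the original orbit of $\varphi_{-t}z'$. In particular it escapes. The two environments differ only inside $B(0,l)$, so the corresponding states are backward and forward asymptotic, respectively. Therefore
\[
F_s^-(z)=F_s^-(\eta^k\cup\xi;z)=F_s^+(\eta^k\cup\xi;z)=F_s^+(\varphi_{-t}z').
\]
This proves the claim. Let $\mathcal N$ be the union of the exceptional null sets over all $k,n,l$.

\paragraph{Step 3: Comparison of two escaping orbits.}
Almost every pair $(z,z')$ of escaping points of $\Sigma_\eta$ has the following properties.
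\begin{enumerate}[(a)]
\item The velocity never vanishes on either orbit. Indeed, $\{v=0\}$ has dimension $d-1$ in $\Sigma_\eta$. The orbits through it form a smooth image of a manifold of dimension $d<2d-1$.
\item For no $k$ is the remote future of $z'$ part of the $\eta^k$-orbit that continues the remote past of $z$, traversed in either direction. For fixed $z$ and $k$, this excludes at most two orbits of points $z'$.
\item For every $j\in\N$ and almost every $t$, we have $(\varphi_{-j}z,\varphi_jz',t)\notin\mathcal N$. This follows from Fubini's theorem and the invariance of $\ell_\eta$.
\end{enumerate}
Fix such a pair, and choose $k$ so that the positions of $z$ and $z'$ lie in $B(0,k)$. Choose $t_0$ so that the orbit of $z$ up to time $-t_0$ and the orbit of $z'$ from time $t_0$ on miss the deleted scatterers. These two rays are solutions in $U_{\eta^k}$.

By (a) and $\phi\geq0$, we have $U_{\eta^k}\leq U_\eta<E$ along both original orbits. Moreover $U_{\eta^k}=0$ on $B(0,k)$. So the endpoints of the two rays lie in the same component of $\{U_{\eta^k}<E\}$. By (b), Lemma \ref{lem:join} applies. It gives $n$, $l$ and an interval $J$ such that, for each $\tau\in J$, some $\xi\in\Gamma_l^n$ produces an orbit of $\eta^k\cup\xi$ that equals $\varphi_tz$ near $t=-\infty$ and $\varphi_{t-\tau}z'$ near $t=+\infty$. We enlarge $l$ so that $B(0,l)$ also contains the deleted scatterers.

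For large $j$ we have $\varphi_{-j}z\in\Sigma^l_-$ and $\varphi_jz'\in\Sigma^l_+$. By uniqueness of solutions, the modified orbit passes through these two points at the times $-j$ and $j+\tau$. Hence $(\varphi_{-j}z,\varphi_jz',2j+\tau)$ is linked for every $\tau\in J$. By (c) and \eqref{eq:link},
\[
F^-(\varphi_sz)=F^+(\varphi_{s-\tau}z')\qquad\text{for all $s\in\Q$ and almost all }\tau\in J.
\]
Thus $t\mapsto F^+(\varphi_tz')$ is almost everywhere constant on each interval $s-J$. These intervals overlap and cover $\R$, so it is almost everywhere constant on $\R$. Taking $s=0$, we see that the constant is $F^-(z)$. Since the constant depends only on $z'$, Fubini's theorem shows that $F^-$ is almost everywhere constant on the escaping part of $\Sigma_\eta$.

\paragraph{Step 4: Conclusion.}
For $i=0,1$, consider the event that $F^-(\eta;\cdot)=i$ on a set of escaping points of positive measure. Both events are translation invariant, so each has probability zero or one. By Step 3, they almost surely do not occur together. One of them therefore has probability zero. By Lemma \ref{lem:inv}, $F^-$ is $\mu$-almost everywhere constant on $\esc$. \qed

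\subsection{Proof of Theorem \ref{thm:v}}\label{sec:pv}

By Birkhoff's theorem, $q_\omega(t)/t\to(\Pi v)(\omega)$ almost everywhere, both as $t\to+\infty$ and as $t\to-\infty$. Hence $\Pi v=0$ almost everywhere outside $\esc$. If $\mu(\esc)>0$, then by Theorem \ref{thm:K} the function $\Pi v$ equals on $\esc$ the mean of $v$ over this set. The map $(\eta,v)\mapsto(\eta,-v)$ preserves $\mu$ and $\esc$, so the mean is zero. In both cases $\Pi v=0$.

The components of $v$ therefore lie in $\mathcal D\cap(\ker L)^\perp$. By Theorem \ref{thm:an}, the sum of their spectral measures has a density $\sigma$ that is real analytic on $\R\setminus\{0\}$, and $C_v(t)\to0$. Since $C_v$ is real, $\sigma$ is even. Since $C_v(0)>0$, it does not vanish identically on either half-line, so its zeros there are isolated. Finally, the Kubo integral equals $-i\sum_j\langle v_j,(L-\nu-i\epsilon)^{-1}v_j\rangle$, and Theorem \ref{thm:an}(ii) gives the last assertion. \qed

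\appendix

\section{Known results used in the proofs}\label{app:known}

\subsection{Poisson processes}

Let $\eta$ be a Poisson process with a diffuse $\sigma$-finite intensity $\Lambda$. For measurable $H\geq0$, the Mecke formula states that
\begin{equation}\label{eq:mecke}
\EE\sum_{\xi}H(\xi,\eta)=\int\Lambda^{\otimes n}(\dd\xi)\,\EE\,H(\xi,\eta\cup\xi),
\end{equation}
where the sum runs over the $n$-tuples of distinct points of $\eta$. For $h\geq0$ and a measurable set $S$,
\begin{equation}\label{eq:laplace}
\EE\big[\mathbf 1_{\{\eta\cap S=\emptyset\}}e^{-\eta(h)}\big]=\exp\Big(-\Lambda(S)-\int_{S^c}(1-e^{-h})\,\dd\Lambda\Big).
\end{equation}
A stationary, independently marked Poisson process on $\R^d$ is ergodic under translations. For these facts see \cite{lp}.

\subsection{Entropy theory}\label{app:erg}

Let $T$ be an automorphism of a Lebesgue probability space. The following holds \cite{rs,rokhlin}.
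\begin{enumerate}[(i)]
\item For a finite partition $\mathcal P$, the tails $\bigcap_n\bigvee_{j\geq n}T^{-j}\mathcal P$ and $\bigcap_n\bigvee_{j\geq n}T^{j}\mathcal P$ agree modulo null sets. Both equal the Pinsker $\sigma$-algebra of the factor generated by $\mathcal P$.
\item If these tails are trivial for an increasing sequence of finite partitions that generates the $\sigma$-algebra, then $T$ is a Kolmogorov automorphism.
\end{enumerate}
A measurable flow whose time-one map is a Kolmogorov automorphism is a Kolmogorov flow \cite{rudolph}.

\section{Proof of Lemma \ref{lem:inv}}\label{app:inv}

Translation invariance of $\PP$ and Fubini's theorem give, for $H\geq0$ on $\R^d\times\Omega$,
\begin{equation}\label{eq:campbell}
\EE\int H\big(x,(\eta-x,v)\big)\,\dd\ell_\eta(x,v)=Z\int\dd x\int H(x,\omega)\,\dd\mu(\omega).
\end{equation}
The statement on null sets follows at once. Let $I$ be the indicator of the unit cube, and let $F\geq0$. We apply \eqref{eq:campbell}, the invariance of $\ell_\eta$, and \eqref{eq:campbell} again:
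\begin{align*}
Z\int F\circ T_t\,\dd\mu&=\EE\int I(x)\,F(\eta;\varphi_t^\eta z)\,\dd\ell_\eta(z)\\
&=\EE\int I\big(x+q_{(\eta-x,v)}(-t)\big)\,F(\eta;z)\,\dd\ell_\eta(z)=Z\int F\,\dd\mu .
\end{align*}
Hence $T_t$ preserves $\mu$. \qed

\end{document}
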